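\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newenvironment{preuve}[1][]
{\vskip 2mm \noindent{\bf Proof#1. }}{\hfill$\Box$ \vskip 2mm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{spec}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The limit law of the spectral gap\\ of random complex divisors}
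\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 2$, we find the limit law of the spectral gap of a random degree $d$ hypersurface of $\C P^n$ with its induced Fubini--Study metric. The gap misses the Bourguignon--Li--Yau bound by $(c_n+o(1))/d$, where $c_n>0$. It fluctuates at the scale $d^{-1-n/2}$, and the rescaled fluctuation converges in law to the least eigenvalue of a $U(n+1)$-invariant Gaussian matrix. We prove the analogous results for every eigenvalue of fixed index of a random divisor in any projective manifold. The first correction and the limit covariance are given by universal formulas. The main tool is a regularity estimate: a function with bounded Laplacian on the divisor is within $d^{-1+o(1)}$ of an ambient function of $C^2$ norm $d^{o(1)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

A random polynomial of large degree defines a random Riemannian manifold, namely its complex zero set with the metric induced by the projective space. Ancona and Gayet~\cite{AG1} gave probabilistic bounds for its systole, curvature, injectivity radius and spectral gap. They asked for the laws of the metric observables, and for a better estimate of the gap. In this paper we find the asymptotic law of the gap, and of all the low eigenvalues.

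\subsection{Plane curves}

Let
$$P=\sum_{i+j+k=d}a_{ijk}\sqrt{\frac{d!}{i!\,j!\,k!}}\,X_0^iX_1^jX_2^k,$$
where the $a_{ijk}$ are independent standard complex Gaussian variables. We scale the Fubini--Study metric so that lines have area $1$, and write $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the Laplace eigenvalues of the curve $Z(P)\subset\C P^2$.

By Bourguignon, Li and Yau~\cite{BLY}, every smooth curve of degree $d\geq2$ satisfies $\lambda_1\leq6\pi$. (The value $6$ quoted in~\cite{AG1} corresponds to lines of area $\pi$.) There is no positive deterministic lower bound, since a curve can be almost reducible. With probability tending to one, \cite{AG1} gives a lower bound of the form $\exp(-d^C)$. The sequel~\cite{AG2} improves it to $d^{-10}$, and asks whether the upper bound can be improved in probability. Our first result is the following.

\begin{theorem}\label{plane}
There exist a constant $c>0$, a deterministic sequence
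$$\bar\lambda_d=6\pi-\frac cd+o\Big(\frac1d\Big),$$
and a centered Gaussian symmetric operator $\mathcal G$ on $\mathfrak{su}(3)\simeq\R^8$, with $U(3)$-invariant law, such that
$$d^2\big(\lambda_1(Z(P))-\bar\lambda_d,\ \dots,\ \lambda_8(Z(P))-\bar\lambda_d\big)\underset{d\to\infty}{\longrightarrow}(\gamma_1,\dots,\gamma_8)\quad\text{in law}.$$
Here $\gamma_1<\dots<\gamma_8$ are the eigenvalues of $\mathcal G$, which are almost surely distinct.
\end{theorem}

Since the genus is equivalent to $d^2/2$, the fluctuations of the gap have the order of the inverse of the genus. For Weil--Petersson random hyperbolic surfaces, the gap tends to $1/4$ by Anantharaman and Monk~\cite{AM}, at a polynomial rate by Hide, Macera and Thomas~\cite{HMT}. The problem of its limit law in that model is discussed in~\cite[\S8.1]{Petri}.

\subsection{The K\"ahler setting}

Let $X$ be a connected projective manifold of dimension $n\geq2$, and $(L,h)\to X$ a Hermitian line bundle with positive curvature $\omega=c_1(L,h)$ and K\"ahler metric $g_\omega$. Let $s\in H^0(X,L^d)$ be Gaussian for the $L^2$ product. For large $d$, the divisor $Z=Z(s)$ is almost surely smooth, and we give it the metric $g_{\omega|Z}$. We denote by $\mu$ and $\nu$ the volume measures of $X$ and $Z$, normalized to have mass $1$. Set
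$$H=-\Delta_Z,\qquad H_X=-\frac{n-1}n\Delta_X,$$
and let $\lambda_j(Z)$ and $\Lambda_j$, $j\geq0$, be the eigenvalues of these two nonnegative operators, counted with multiplicity.

\begin{theorem}\label{shift}
There exists $\kappa_n>0$, depending only on $n$, such that for every $(X,L,h)$ as above and every $j$,
$$d\,\big(\lambda_j(Z)-\Lambda_j\big)\underset{d\to\infty}{\longrightarrow}-\kappa_n\Lambda_j^2\quad\text{in probability}.$$
\end{theorem}

To describe the fluctuations, write $\ddc=2i\partial\bar\partial$. A real $(1,1)$-form $\alpha$ is \emph{primitive} if $\alpha\wedge\omega^{n-1}=0$, and $|\alpha|^2$ denotes the sum of the squares of its eigenvalues relative to $\omega$. Let $\mathfrak p\simeq\mathfrak{su}(n)$ be the space of constant primitive forms on $\C^n$. For an eigenvalue $\lambda>0$ of $H_X$, let $V_\lambda\subset L^2(\mu)$ be the real eigenspace. For $u\in V_\lambda$, define
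\begin{equation}\label{qu}
\alpha_u=\ddc u-\frac1n(\Delta_Xu)\,\omega,\qquad
q_u=\frac{\lambda^2}{n-1}u^2-\frac{2\lambda}n|\nabla u|^2+\frac1n|\alpha_u|^2.
\end{equation}
The form $\alpha_u$ is primitive. We say that an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(d^{-k})$ for every $k$.

\begin{theorem}\label{main}
There exists a $U(n)$-invariant quadratic form $\Sigma_n$ on $\R\oplus\Sym^2\mathfrak p$, depending only on $n$ and satisfying
\begin{equation}\label{lower}
\Sigma_n(q,S)\geq\frac{q^2}{16\pi^2},
\end{equation}
with the following property. For every $(X,L,h)$ and every eigenvalue $\lambda>0$ of $H_X$, there are deterministic symmetric operators $A_d$ and random symmetric operators $G_d$ on $V_\lambda$ such that:
\begin{enumerate}
\item w.o.p., the $\lambda_j(Z)$ with $\Lambda_j=\lambda$ are the eigenvalues of $A_d+d^{-1-n/2}G_d$;
\item $A_d=(\lambda-\kappa_n\lambda^2/d)\,\mathrm{Id}+o(1/d)$;
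\item $G_d$ converges in law to the centered Gaussian operator $\mathcal G_\lambda$ such that, for all finite families $c_j\in\R$ and $u_j\in V_\lambda$,
$$\Var\sum_jc_j\langle\mathcal G_\lambda u_j,u_j\rangle=\frac1{\vol X}\int_X\Sigma_n\Big(\sum_jc_jq_{u_j},\ \sum_jc_j\,\alpha_{u_j}\otimes\alpha_{u_j}\Big)\dd\mu.$$
\end{enumerate}
\end{theorem}

If $u\neq0$, then $q_u>0$ at a maximum of $|u|$. Hence by~(\ref{lower}) the limit is never trivial. In particular:

\begin{corollary}
If $\Lambda_j>0$ is simple, with unit eigenfunction $u$, then $d^{1+n/2}(\lambda_j(Z)-A_d)$ converges in law to a centered Gaussian variable of variance at least $\frac1{16\pi^2\vol X}\int q_u^2\dd\mu>0$.
\end{corollary}

On $\C P^n$, the eigenvalues of $H_X$ are the numbers $4\pi\frac{n-1}nk(k+n)$. The first positive one is the bound of~\cite{BLY}, and its eigenspace is $\mathfrak{su}(n+1)$. So Theorem~\ref{plane} is a special case of the next statement.

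\begin{corollary}\label{proj}
Let $(X,L,h)=(\C P^n,\mathcal O(1),h_{FS})$. For every eigenvalue $\lambda>0$ of $H_X$, the operator $A_d$ can be taken scalar, the law of $\mathcal G_\lambda$ is $U(n+1)$-invariant, and the eigenvalues of $\mathcal G_\lambda$ are almost surely simple. They form the joint limit in law of the variables $d^{1+n/2}(\lambda_j(Z)-A_d)$ with $\Lambda_j=\lambda$.
\end{corollary}

The proofs rest on an estimate which holds on the whole divisor, including its thin necks. For $\psi\in C^\infty(Z)$, let $\|\psi\|_*=\|\psi\|_\infty+\|H\psi\|_\infty$.

\begin{theorem}\label{reg}
Let $\delta>0$. W.o.p., for every $\psi\in C^\infty(Z)$ there exists $g\in C^\infty(X)$ such that
$$\|g\|_{C^2(X)}+d\,\|\psi-g\|_{L^\infty(Z)}\leq d^\delta\|\psi\|_*.$$
\end{theorem}

The closest earlier limit theorems are of two kinds. For the integral of a fixed smooth form over a random zero set, asymptotic normality is due to Sodin and Tsirelson~\cite{ST} and Shiffman and Zelditch~\cite{SZ}; see Guo~\cite{Guo} for higher codimension. Such an integral accounts for the term $q_u$ above. The term $\alpha_u\otimes\alpha_u$ comes from a nonlocal functional, which involves the resolvent of $Z$. For random operators on Euclidean domains, Gaussian fluctuations of simple eigenvalues were proved by Biskup, Fukushima and K\"onig~\cite{BFK} and by Duerinckx~\cite{Du}. The usual central limit scale of stochastic homogenization would here be $d^{-n/2}$. Our fluctuations are $d$ times smaller.

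\medskip\noindent
{\bf Open questions.} We define $\kappa_n$ and $\Sigma_n$ through the zero set of the Bargmann--Fock field, but we do not compute them. Do they have closed forms? Does $A_d$ have a full expansion in powers of $1/d$? What is the limit law in higher codimension?

\medskip\noindent
{\bf Idea of the proofs.} An ambient eigenfunction satisfies $(H-\lambda)u=\rho$ on $Z$, where $\rho$ is bounded and oscillates at the scale $d^{-1/2}$. The eigenvalue moves by the integral of $\rho u$, minus the energy of a corrector for $\rho$. Both terms have to be kept. We show that the energy can be replaced by that of a corrector with a large mass, which is local. For this we resample $s$ in one cell of size $d^{-1/2}$, see Proposition~\ref{local}. Two facts of complex geometry make the effect very small: affine functions are harmonic on every divisor, and the Poincar\'e--Lelong formula gains two derivatives. The local energy satisfies a central limit theorem, see Proposition~\ref{clt}. Finally, Theorem~\ref{reg} is deduced in Section~\ref{secreg} from a local Poincar\'e inequality, which comes from a fibration argument in the style of Milnor~\cite{Milnor}.

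Several methods are borrowed. Massive correctors and resampling are used as in Gloria--Otto~\cite{GO} and Nolen~\cite{Nolen}. The iteration behind Theorem~\ref{reg} is that of Avellaneda and Lin~\cite{AL}; see~\cite{AS,AD} for large-scale regularity in random media. Almost independence of Gaussian analytic functions is exploited in~\cite{NSV}.

\section{Preliminaries}

We set $m=n-1$ and $\ep=d^{-1/2}$, and call $d\,g_\omega$ the \emph{microscopic metric}. Balls $B(x,t)$ are always ambient balls. Constants $C,c>0$ do not depend on $d$.

We write $A\prec B$, or $A=O_\prec(B)$, if for every $\delta>0$ we have $|A|\leq d^\delta B$ w.o.p. When $A$ and $B$ depend on a ball, a test function or a spectral parameter, the event is the same for all of them. A quantity is \emph{negligible} if it is $\prec d^{-k}$ for every $k$.

\subsection{The Bergman kernel}

For $x\in X$ choose, with uniform bounds, holomorphic coordinates $z$ centered at $x$ and a holomorphic frame $e_x$ of $L$ such that $|e_x|^2=e^{-\pi|z|^2+O(|z|^3)}$. Then $g_\omega$ is Euclidean up to $O(|z|)$. Put $\zeta=z/\ep$ and $\B_b=\{|\zeta|\leq b\}$.

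We normalize $s$ so that its covariance is $d^{-n}K_d$, where $K_d$ is the Bergman kernel, and we write $s=S_x(\zeta)e_x^d$. On $\B_{d^{1/10}}$,
\begin{equation}\label{weight}
|s|=|S_x|\,e^{-\pi|\zeta|^2/2}\big(1+O(\ep|\zeta|^3)\big).
\end{equation}
We use the standard estimates for $K_d$ in the following form.

\begin{theorem}[\cite{MM2}, {\cite[Theorem 4.2.1]{MM1}}, \cite{BBS}]\label{berg}
We have $d^{-n}|K_d(x,y)|\leq Ce^{-c\dist(x,y)/\ep}$. Moreover, uniformly for $x\in X$, $1\leq b\leq d^{1/10}$ and $\zeta,\zeta'\in\B_b$,
$$\big|\E\,S_x(\zeta)\overline{S_x(\zeta')}-e^{\pi\zeta\cdot\bar\zeta'}\big|\leq C\ep\,b^C\,e^{\pi(|\zeta|^2+|\zeta'|^2)/2}.$$
\end{theorem}

Let $j^1s=(s,\ep\nabla s)$. By Theorem~\ref{berg} and Cauchy's estimates, $\E|s(x)|^2\to1$ uniformly, and $j^1s(x)$ is a uniformly nondegenerate Gaussian vector of $\C^{n+1}$. The covariance of $j^1s(x)$ and $j^1s(y)$ tends to $0$ as $\dist(x,y)/\ep\to\infty$.

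\subsection{Upper bounds and transversality}

\begin{lemma}\label{gauss}
\begin{enumerate}
\item For each $k$, the microscopic $C^k$ norm of $s$ is $\prec1$.
\item The mean of $\big|\log|s|\big|$ over any ball of radius at least $\ep$ is $\prec1$.
\item For each $k\geq1$ and large $d$, $\ \mathbb P\big(\min_X|j^1s|\leq d^{-k}\big)\leq d^{n+1-2k}$.
\end{enumerate}
\end{lemma}

\begin{preuve}
On one ball of radius $\ep$, the quantities in 1 and 2 have bounded moments of all orders, by the inequalities of Cauchy and Jensen. We cover $X$ by $O(d^n)$ such balls with bounded overlap and apply Markov's inequality.

For 3, suppose that the microscopic $C^2$ norm is at most $K$ and that $|j^1s|\leq\theta$ somewhere. Then $|j^1s|\leq C\theta$ at some point of a fixed net of microscopic mesh $\theta/K$. The net has $O(d^n(K/\theta)^{2n})$ points, and each contributes a probability $O(\theta^{2n+2})$. Take $\theta=d^{-k}$ and $K=d^{1/(4n)}$.
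\end{preuve}

\subsection{Local graphs and resampling}\label{cells}

\begin{lemma}\label{graph}
Let $s'$ be a Gaussian holomorphic section of $L^d$ over an open set $U$, with $\E|s'|^2\geq1/2$, coupled with $s$. Suppose that on some event $\sup_U|s-s'|$ is negligible. Then on this event, $\int_U\big|\log|s/s'|\big|\dd\mu$ is negligible, and at distance at least $\ep$ from $\partial U$ the divisor $Z(s')$ is a normal graph over $Z(s)$ with negligible $C^1$ norm.
\end{lemma}

\begin{preuve}
We have $\big|\log|s/s'|\big|\leq|s-s'|\,(|s|^{-1}+|s'|^{-1})$, and the last factor has bounded expectation. Markov's inequality gives the first claim. For the second, fix $k$. The derivatives of $s-s'$ are negligible by Cauchy's estimates. If $\min|j^1s|\geq d^{-k}$, the implicit function theorem and Lemma~\ref{gauss}.1 give the graph, with a loss of a fixed power of $d$. By Lemma~\ref{gauss}.3, it remains to take $k$ large.
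\end{preuve}

Partition $X$ into $O(d^n)$ cells $Q_i$ of diameter at most $\ep$ and volume at least $c\ep^{2n}$. Let $s_i\in H^0(X,L^d)$ be independent complex Gaussian sections with covariances $d^{-n}\int_{Q_i}K_d(x,y)K_d(y,x')\dd\vol(y)$. By the reproducing property we may assume that $s=\sum_is_i$.

To \emph{resample} some cells is to replace the corresponding $s_i$ by independent copies. By the exponential decay of $K_d$, for any fixed $\delta>0$ this changes $s$ negligibly at distance at least $\ep d^\delta$ from these cells. So Lemma~\ref{graph} applies there.

\subsection{Integrals over the divisor}

On $Z$ we have $(\Delta_Zg)\,\omega^m=m\,\ddc g\wedge\omega^{m-1}$. Hence an ambient function satisfies $|Hg|\leq C|\nabla^2g|$. Call a function \emph{affine} if it is real-affine in one of our holomorphic charts. Such a function is pluriharmonic, so it is harmonic on $Z$. We often use Caccioppoli's inequality
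\begin{equation}\label{cacc}
\int\chi^2|\nabla f|^2\dd\nu\leq\int\big(2\chi^2|f||Hf|+4|f|^2|\nabla\chi|^2\big)\dd\nu.
\end{equation}

For a smooth primitive form $\alpha$ on $X$, define the bounded function $\rho_\alpha$ on $Z$ by $\rho_\alpha\,\omega^m=-m\,\alpha\wedge\omega^{m-1}$. Then
\begin{equation}\label{resid}
(H-\lambda)u=\rho_{\alpha_u}\quad\text{for }u\in V_\lambda.
\end{equation}
For a smooth $(m,m)$-form $\beta$, the Poincar\'e--Lelong formula reads
\begin{equation}\label{PL}
\frac1d\int_Z\beta=\int_X\beta\wedge\omega+\frac{\ep^2}{2\pi}\int_X\log|s|\ \ddc\beta.
\end{equation}

\begin{lemma}\label{avg}
Fix a smooth primitive form $\alpha$. For $\varphi,g\in C^\infty(X)$ with $\|g\|_{C^2}\leq1$, the three quantities
$$\int\varphi\dd\nu-\int\varphi\dd\mu,\qquad\int\varphi\rho_\alpha\dd\nu,\qquad\int\varphi\,Hg\dd\nu-\int\varphi\,H_Xg\dd\mu$$
are bounded by $C\ep^2\int\big|\log|s|\big|\,(|\varphi|+|\nabla\varphi|+|\nabla^2\varphi|)\dd\mu$. In particular they are $\prec\ep^2\|\varphi\|_{C^2}$.
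\end{lemma}

\begin{preuve}
Apply~(\ref{PL}) to $\varphi\,\omega^m$, to $\varphi\,\alpha\wedge\omega^{m-1}$, and to $\varphi\,\ddc g\wedge\omega^{m-1}$. In the last case $\ddc\beta=\ddc\varphi\wedge\ddc g\wedge\omega^{m-1}$.
\end{preuve}

Taking bump functions, we see that $\ep^{-2n}\nu(B(x,\ep))$ has bounded moments, and that for every $\delta>0$, w.o.p.,
\begin{equation}\label{ahl}
C^{-1}t^{2n}\leq\nu(B(x,t))\leq Ct^{2n}\quad\text{for all }x\in X\text{ and }\ep d^\delta\leq t\leq1.
\end{equation}
In particular $Z$ is $\ep d^\delta$-dense. Together with Landau's inequality $\|\nabla g\|^2_\infty\leq C\|g\|_\infty\|g\|_{C^2}$, this gives
\begin{equation}\label{landau}
\|g\|_{C^2}\prec1\quad\Longrightarrow\quad\|g\|_{L^\infty(X)}+\|\nabla g\|^2_{L^\infty(X)}\prec\|g\|_{L^\infty(Z)}+\ep^2.
\end{equation}

\section{Proofs of the theorems}

In this section we assume Theorem~\ref{reg}. Its proof, in Section~\ref{secreg}, uses only the preliminaries.

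\subsection{Correctors}

Let $0<r\leq1$ and suppose that $|g|+r|\nabla g|\leq M$ on $X$. Then $|g|\geq|g(x)|/2$ on the ball of radius $r|g(x)|/(2M)$ around $x$, so that
\begin{equation}\label{interp}
|g(x)|^{2n+2}\leq CM^{2n}\,r^{-2n}\int_{B(x,r)}|g|^2\dd\mu.
\end{equation}
We first locate the spectrum roughly.

\begin{lemma}\label{rough}
For every $j$, $\ \lambda_j(Z)-\Lambda_j\prec\ep^2$.
\end{lemma}

\begin{preuve}
Restrict the first $j+1$ eigenfunctions of $H_X$ to $Z$. Lemma~\ref{avg} and the min-max principle give $\lambda_j(Z)\leq\Lambda_j+O_\prec(\ep^2)$.

Conversely, let $\psi_0,\dots,\psi_j$ be the first eigenfunctions of $H$, orthonormal in $L^2(\nu)$, and let $g_0,\dots,g_j$ be given by Theorem~\ref{reg}. With $M=\|\psi_k\|_\infty$ we have $\|g_k\|_{C^2}\prec M$, $\|g_k\|_\infty\geq M/2$ and $\int g_k^2\dd\mu=1+O_\prec(\ep^2M^2)$. So~(\ref{interp}) gives $M\prec1$. By Lemma~\ref{avg},
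$$\int g_kg_l\dd\mu=\delta_{kl}+O_\prec(\ep^2),\qquad\int g_kH_Xg_l\dd\mu=\int\psi_kHg_l\dd\nu+O_\prec(\ep^2)=\lambda_k(Z)\delta_{kl}+O_\prec(\ep^2).$$
The min-max principle on $X$ concludes.
\end{preuve}

Fix an eigenvalue $\lambda>0$ of $H_X$, and a circle $\Gamma$ centered at $\lambda$ whose closed disc contains no other eigenvalue of $H_X$. Fix a small $\delta_0>0$, to be chosen in \S\ref{secclt}. Put
$$\mathcal R=[d^{\delta_0},4d^{\delta_0}],\qquad w_R=-\frac d{R^2},\qquad\mathcal W=\Gamma\cup\{w_R:R\in\mathcal R\},\qquad\eta=d^{-\delta_0/(n+1)}.$$
For a fixed smooth primitive form $\alpha$, with $\rho=\rho_\alpha$, and for $w\in\mathcal W$, define the \emph{corrector} and its \emph{energy} by
$$v_w=-(H-w)^{-1}\rho,\qquad T_w(\alpha)=-d\int\rho\,v_w\dd\nu.$$
By Lemma~\ref{rough}, w.o.p. $\dist(\Gamma,\spec H)\geq\frac12\dist(\Gamma,\spec H_X)$. When this fails, we set $T_w=0$ for $w\in\Gamma$. Thus $|T_w|\leq Cd$ always, and the exceptional events do not affect the moments below.

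\begin{lemma}\label{corr}
For $w\in\mathcal W$, $\ (1+|w|)\,\|v_w\|_\infty\prec\eta$.
\end{lemma}

\begin{preuve}
First let $w\in\Gamma$ and $\psi=v_w/(1+\|v_w\|_\infty)$, so that $\|\psi\|_*\leq C$. Let $g$ be given by Theorem~\ref{reg} and let $\varphi=(H_X-w)^{-1}\bar g$. Schauder's estimates on $X$ give $\|\varphi\|_{C^2}\prec1$. By Lemma~\ref{avg},
$$\int|g|^2\dd\mu=\int\psi\,(H-w)\varphi\dd\nu+O_\prec(\ep^2)=-\frac{\int\rho\varphi\dd\nu}{1+\|v_w\|_\infty}+O_\prec(\ep^2)\prec\ep^2.$$
By~(\ref{interp}), $\|\psi\|_\infty\prec\ep^{1/(n+1)}\leq\eta$. The same bound follows for $v_w$.

Now let $w=w_R=-r^{-2}$, where $r=R\ep$, and write $v=v_w$. The maximum principle gives $|v|\leq Cr^2$, hence $\|v\|_*\leq C$. Let $g$ be given by Theorem~\ref{reg}. By~(\ref{landau}), $|\nabla^kg|\prec r^{2-k}$ for $k=0,1,2$.

Embed $X$ isometrically in a Euclidean space, fix $x\in X$, and put $\chi(y)=\exp(-c\sqrt{1+|y-x|^2/r^2})$. For $c$ small we have $|\nabla^k\chi|\leq r^{-k}\chi$ for $k\leq2$, and $|H\chi|\leq r^{-2}\chi$. Testing $(H+r^{-2})v=-\rho$ against $\chi v$ gives
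$$\frac1{2r^2}\int\chi v^2\dd\nu\leq-\int\chi\rho\,(v-g)\dd\nu-\int\chi g\,\rho\dd\nu\prec\ep^2r^{2n}.$$
Here we used Lemma~\ref{avg}, the bounds $|\nabla^k(\chi g)|\prec\chi$ for $k\leq2$, and $\int\chi\big|\log|s|\big|\dd\mu\prec r^{2n}$, which follows from Lemma~\ref{gauss}.2. Since $|\nabla^k(\chi g^2)|\prec r^2\chi$, Lemma~\ref{avg} then gives $\int\chi g^2\dd\mu\prec r^{2n+4}R^{-2}$. By~(\ref{interp}), $|g(x)|\prec r^2R^{-1/(n+1)}\leq r^2\eta$. Finally $|v-g|\prec\ep^2\leq r^2\eta$.
\end{preuve}

\subsection{Localization of the energy}

At the scale of its fluctuations, the energy does not depend on the spectral parameter.

\begin{proposition}\label{local}
Uniformly for $w_1,w_2\in\mathcal W$,
$$\E|T_{w_1}-T_{w_2}|+d^n\Var(T_{w_1}-T_{w_2})\leq C\eta^{1/2}.$$
\end{proposition}

\begin{preuve}
Since $Hv_w=wv_w-\rho$, Lemma~\ref{corr} gives $\|v_{w_1}\|_*\prec1$ and $\|v_{w_1}-v_{w_2}\|_*\prec\eta$. We apply Theorem~\ref{reg} to these two functions. We obtain ambient functions $g_w$, for $w\in\{w_1,w_2\}$, with
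\begin{equation}\label{split}
\|g_w\|_{C^2}+\ep^{-2}\|v_w-g_w\|_{L^\infty(Z)}\prec1,
\end{equation}
such that $g_{w_1}-g_{w_2}$ and $v_{w_1}-v_{w_2}$ satisfy~(\ref{split}) with $\eta$ in place of $1$. Lemma~\ref{avg} then gives $T_{w_1}-T_{w_2}\prec\eta$, which bounds the expectation. Moreover, by~(\ref{landau}) and Lemma~\ref{corr},
\begin{equation}\label{small}
(1+|w|)\big(\|g_w\|_\infty+\|\nabla g_w\|_\infty^2\big)\prec\eta.
\end{equation}

To bound the variance, resample one cell $Q_i$ and mark the new objects with a prime. Let $x\in Q_i$, let $\delta>0$ be small, and put $\ell=\ep d^\delta$. We write $A\lesssim B$ for $A\prec d^{C\delta}B$, with $C$ depending only on $n$. Let $\chi$ be a cutoff equal to $1$ on $B(x,2\ell)$, supported in $B(x,3\ell)$, with $|\nabla^k\chi|\leq C\ell^{-k}$.

By Lemma~\ref{graph} we identify $Z$ and $Z'$ outside $B(x,\ell)$. This changes the metric, the measure, the function $\rho$ and the coordinates negligibly. The correctors are bounded in $L^\infty$ and in $H^1(\nu)$, and $|w|\leq d$. So the identities below hold up to negligible errors, which we omit.

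Fix $w\in\{w_1,w_2\}$ and drop it from the notation. Let $a$ be the affine Taylor polynomial of $g$ at $x$, and put $f=v-a$. By~(\ref{split}), (\ref{small}) and~(\ref{cacc}), on $B(x,4\ell)$ we have
\begin{equation}\label{af}
(1+|w|)(|a|+|\nabla a|^2)\lesssim\eta,\qquad|f|\lesssim\ep^2,\qquad\|\nabla f\|_{L^2(B(x,3\ell),\nu)}\lesssim\ep^{n+1}.
\end{equation}
The last two bounds gain a factor $\eta$ for $f_{w_1}-f_{w_2}$. The same holds for $a'$ and $f'$.

Set $W(\varphi,\psi)=\int\nabla\chi\cdot(\varphi\nabla\psi-\psi\nabla\varphi)\dd\nu$, an integral over the common part of $Z$ and $Z'$. Test the equation of $v$ against $(1-\chi)v'$, test that of $v'$ against $(1-\chi)v$, and subtract. We get $\int(1-\chi)\rho\,(v'-v)\dd\nu=-W(v,v')$. Hence
\begin{equation}\label{green}
\ep^2(T-T')=\int\chi\rho'v'\dd\nu'-\int\chi\rho v\dd\nu-W(v,v').
\end{equation}
If $\varphi$ and $\psi$ are both defined on $Z\cap B(x,4\ell)$, then $W(\varphi,\psi)=\int\chi(\varphi H\psi-\psi H\varphi)\dd\nu$, and likewise on $Z'$. Since $a$ and $a'$ are harmonic on both divisors,
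$$W(a,a')=0,\qquad W(a,v')=\int\chi a\,(wv'-\rho')\dd\nu',\qquad W(v,a')=-\int\chi a'(wv-\rho)\dd\nu.$$
We insert $W(v,v')=W(f,f')+W(a,v')+W(v,a')-W(a,a')$ in~(\ref{green}). This gives $\ep^2(T-T')=I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=\int\chi\rho'f'\dd\nu'-\int\chi\rho f\dd\nu-W(f,f'),&
I_2&=w\int\chi a'f\dd\nu-w\int\chi af'\dd\nu',\\
I_3&=\int\chi\,(a+a')\,(\rho'\dd\nu'-\rho\dd\nu),&
I_4&=-w\int\chi\,aa'\,(\mathrm d\nu'-\mathrm d\nu).
\end{align*}

The term $I_1$ depends on $w$ only through $f$ and $f'$. So~(\ref{af}) gives $I_1(w_1)-I_1(w_2)\lesssim\eta\,\ep^{2n+2}$. It also gives $I_2\lesssim\eta\,\ep^{2n+2}$.

By~(\ref{PL}), $I_3$ and $I_4$ are constant multiples of $\ep^2\int\log|s'/s|\,\ddc(\chi\beta)$, with $\beta=(a+a')\,\alpha\wedge\omega^{m-1}$ and $\beta=w\,aa'\omega^m$ respectively. The part of this integral outside $B(x,2\ell)$ is negligible by Lemma~\ref{graph}. Inside, $\chi=1$. In the first case $|\ddc\beta|\lesssim\eta^{1/2}$. In the second case $|\ddc\beta|\leq C|w||\nabla a||\nabla a'|\lesssim\eta$, because $a$ and $a'$ are pluriharmonic. By Lemma~\ref{gauss}.2, $|I_3|+|I_4|\lesssim\eta^{1/2}\ep^{2n+2}$.

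Thus $D=T_{w_1}-T_{w_2}$ and its value $D^{(i)}$ after resampling $Q_i$ satisfy $D-D^{(i)}\lesssim\eta^{1/2}d^{-n}$, uniformly in $i$. The Efron--Stein inequality~\cite{Steele} gives
$$\Var D\leq\frac12\sum_i\E|D-D^{(i)}|^2\leq Cd^{C\delta}\,\eta\,d^{-n}.$$
It remains to choose $\delta$ small compared with $\delta_0$.
\end{preuve}

\subsection{The Bargmann--Fock limit}\label{secclt}

Fix smooth real functions $p,q$ on $X$, finitely many smooth primitive forms $\alpha_j$, and reals $c_j$. For $R\in\mathcal R$, set
$$F=\int\Big(p\,|s|^2+\frac q{2\pi}\log|s|\Big)\dd\mu-\sum_jc_jT_{w_R}(\alpha_j),\qquad\xi=\Big(p,\ q,\ \sum_jc_j\,\alpha_j\otimes\alpha_j\Big).$$
In a unitary frame, $\xi(x)$ belongs to $\mathcal E=\R^2\oplus\Sym^2\mathfrak p$. The term $p\,|s|^2$ serves only to prove~(\ref{lower}).

\begin{proposition}\label{clt}
There exist $k_\infty>0$ and a nonnegative $U(n)$-invariant quadratic form $\Sigma$ on $\mathcal E$, both depending only on $n$, such that, if $\delta_0$ is small enough,
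$$\E\,T_{w_R}(\alpha)\to k_\infty\int|\alpha|^2\dd\mu,\qquad d^n\Var F\to\frac1{\vol X}\int\Sigma(\xi)\dd\mu,$$
and $d^{n/2}(F-\E F)$ converges in law to a centered Gaussian variable with the latter variance. Moreover $\Sigma(0,q,S)\geq q^2/(16\pi^2)$.
\end{proposition}

\begin{preuve}
In this proof, distances, Laplacians and unmarked integrals refer to the microscopic metric, except that $\vol X$ keeps its meaning. Let $\hat v_j$ be $d$ times the corrector of $\alpha_j$. Then
\begin{equation}\label{micro}
(-\Delta_Z+R^{-2})\,\hat v_j=-\rho_{\alpha_j},\qquad|\hat v_j|\leq CR^2.
\end{equation}
Let $\phi\geq0$ be a smooth radial function on $\C^n$, supported in $\B_1$, of integral $1$. Put $\phi_x(y)=\phi(\dist(x,y))/\int_X\phi(\dist(\cdot,y))$. The microscopic volume of $Z$ is $n$ times that of $X$. Hence $F=\int Y(x)\dd\mu(x)$, where
\begin{equation}\label{density}
Y(x)=\int_X\phi_x\Big(p\,|s|^2+\frac q{2\pi}\log|s|\Big)+\frac1n\sum_jc_j\int_Z\phi_x\,\rho_{\alpha_j}\hat v_j.
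\end{equation}
For every $k$ we have $\|Y(x)\|_{L^k(\mathbb P)}\leq C_kR^2$.

\medskip\noindent
\emph{Step 1: stability.} Let $\hat v,\hat v'$ solve~(\ref{micro}) on two divisors. Suppose that these are identified over $B(x,R^2)$ by a diffeomorphism which changes the metric and the right-hand side by at most $\theta\leq1/2$. Put $f=\hat v-\hat v'$ and $\chi=(e^{-\dist(x,\cdot)/(2R)}-e^{-R/4})_+$. Test both equations against $\chi^2f$, subtract, and bound the error with~(\ref{cacc}). This gives
$$\int_Z\Big(|\nabla(\chi f)|^2+(R^{-2}\chi^2-|\nabla\chi|^2)f^2\Big)\leq CR^4\,\theta\,\vol(Z\cap B(x,R^2)).$$
Since $|\nabla\chi|^2\leq(\chi^2+e^{-R/2})/(2R^2)$, we obtain
\begin{equation}\label{stab}
\int_{Z\cap B(x,2)}|\hat v-\hat v'|^2\leq CR^6\,(\theta+e^{-R/2})\vol(Z\cap B(x,R^2)).
\end{equation}

\noindent
\emph{Step 2: normality.} Let $\tilde Y(x)$ be the conditional expectation of $Y(x)$ given the $s_i$ with $\dist(x,Q_i)\leq2R^2$. By Lemma~\ref{graph} and~(\ref{stab}), resampling all the other cells changes $Y(x)$ negligibly. So $\|Y(x)-\tilde Y(x)\|_{L^2(\mathbb P)}=O(d^{-k})$ for every $k$, uniformly in $x$. In particular $\Cov(Y(x),Y(y))=O(d^{-k})$ when $\dist(x,y)\geq5R^2$.

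The variables $d^{n/2}\int_{Q_i}\tilde Y\dd\mu$ have $L^k$ norms $O(R^2d^{-n/2})$, and they have a dependency graph of degree $O(R^{4n})$. A joint cumulant vanishes unless its indices are connected in this graph, as in~\cite{Janson}. So the $k$-th cumulant of their sum is
$$O\big(d^n\,R^{4n(k-1)}\,(R^2d^{-n/2})^k\big).$$
If $(4n+2)\delta_0<n/6$, this tends to $0$ for every $k\geq3$. The central limit theorem will therefore follow from the convergence of the variance.

\medskip\noindent
\emph{Step 3: the flat model.} Let $S_\infty$ be the Gaussian entire function on $\C^n$ with covariance $e^{\pi\zeta\cdot\bar\zeta'}$. The law of $|s_\infty|=|S_\infty|e^{-\pi|\zeta|^2/2}$ is invariant under translations and under $U(n)$. Its zero set $Z_\infty$ is almost surely smooth and nonempty. For $\alpha\in\mathfrak p$, equation~(\ref{micro}) has a unique bounded solution $\hat v^R$ on $Z_\infty$. Existence follows by exhaustion and the maximum principle, and uniqueness by comparison with the supersolution $|\zeta|^2+4mR^2$.

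For constant $\xi\in\mathcal E$, formula~(\ref{density}) now defines a stationary field $Y_\infty(\zeta;\xi)$, linear in $\xi$, with the same moment bounds as $Y$. Define
$$\Sigma^R(\xi)=\int_{\B_{R^3}}\Cov\big(Y_\infty(0;\xi),Y_\infty(\zeta;\xi)\big)\dd\zeta,\qquad k_R\,|\alpha|^2=-\frac1n\,\E\int_{Z_\infty}\phi\,\rho_\alpha\hat v^R.$$
The second definition makes sense because $U(n)$ acts irreducibly on $\mathfrak p$.

Fix $x\in X$ and $b=R^4$. Let $e_I$ be the monomials, normalized in $L^2(\C^n,e^{-\pi|\zeta|^2})$. For $|I|\leq b^2$, at least half of the mass of $e_I$ lies in $\B_b$, by Markov's inequality. The coefficient of $e_I$ in $S_x$ is the ratio $\langle S_x,e_I\rangle/\langle e_I,e_I\rangle$ of weighted products over $\B_b$. By Theorem~\ref{berg}, these $O(b^{2n})$ coefficients have covariance $\mathrm{Id}+O(\ep b^C)$. Their law is thus within $\ep R^C$, in total variation, of the corresponding law for $S_\infty$.

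We can therefore couple the two fields so that, with probability $1-O(\ep R^C)$, the difference $S_x-S_\infty$ vanishes to order at least $b^2$ at $0$. Both functions are w.o.p. bounded by $e^{2b^2}$ on $\B_b$. By Schwarz's lemma, their difference is then at most $2e^{2b^2}(3/R)^{b^2}$ on $\B_{3R^3}$, which is negligible. On this ball the metric, the weight~(\ref{weight}) and the data differ from their flat and constant versions by $O(\ep R^C)$. We apply Lemma~\ref{graph} and~(\ref{stab}) where the coupling succeeds, and the fourth moment bounds where it fails. We obtain
$$\big\|Y(y)-Y_\infty(\zeta(y);\xi(x))\big\|_{L^2(\mathbb P)}\leq R^C\ep^{1/4}\quad\text{for }\zeta(y)\in\B_{R^3}.$$
We now fix $\delta_0$ small enough. With Step 2 we get, uniformly for $R\in\mathcal R$,
\begin{equation}\label{flat}
\begin{aligned}
\E\,T_{w_R}(\alpha)&=k_R\int|\alpha|^2\dd\mu+O(d^{-1/10}),\\
d^n\Var F&=\frac1{\vol X}\int\Sigma^R(\xi)\dd\mu+O(d^{-1/10}).
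\end{aligned}
\end{equation}

\noindent
\emph{Step 4: removing the mass.} Given a large $R$, choose $d$ with $[R,2R]\subset\mathcal R$. By~(\ref{flat}) and Proposition~\ref{local}, the two quantities
$$k_{R'}\qquad\text{and}\qquad\Big(\int\Sigma^{R'}(\xi)\dd\mu\Big)_+^{1/2}$$
vary by $O(R^{-c})$ when $R'$ runs through $[R,2R]$. Also, the negative part of $\int\Sigma^{R'}(\xi)\dd\mu$ is $O(R^{-c})$. None of these quantities depends on $d$. Summing over dyadic scales, we see that $k_R$ has a limit $k_\infty$, and that $\int\Sigma^R(\xi)\dd\mu$ converges for every choice of data.

The linear forms $\Sigma\mapsto\int\Sigma(\xi)\dd\mu$ separate the invariant quadratic forms on $\mathcal E$, as one sees with data concentrated near a point. Since this space has finite dimension, $\Sigma^R$ converges to a form $\Sigma$. The same data show that $\Sigma\geq0$. By construction $k_\infty$ and $\Sigma$ depend only on $n$. The stated limits now follow from~(\ref{flat}) and Step 2.

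\medskip\noindent
\emph{Step 5: positivity.} Let $|\alpha|=1$ and write $[\psi]=\frac1n\E\int_{Z_\infty}\phi\psi$. By stationarity, the expectation of the vector-valued measure $\hat v^{R'}\nabla\hat v^R\dd\vol_{Z_\infty}$ has constant density, so its pairing with $\nabla\phi$ vanishes. Hence, for $R,R'\geq1$,
$$k_{R'}=-[\rho_\alpha\hat v^{R'}]=\big[\nabla\hat v^R\cdot\nabla\hat v^{R'}+R^{-2}\hat v^R\hat v^{R'}\big].$$
Taking $R'=1$, the Cauchy--Schwarz inequality gives $k_1\leq\sqrt{k_Rk_1}$. Moreover $k_1\geq[(\hat v^1)^2]>0$. Otherwise $\rho_\alpha$ would vanish on $Z_\infty$ for every $\alpha\in\mathfrak p$, whereas on any hyperplane some primitive form has nonzero trace. Thus $k_\infty\geq k_1>0$.

Finally, let $e=(1,0,0)\in\mathcal E$, and denote also by $\Sigma$ the associated bilinear form. For standard complex Gaussian variables $A,A'$ with correlation of modulus $t$,
$$\Cov(|A|^2,|A'|^2)=t^2,\qquad\Cov(|A|^2,\log|A'|)=t^2/2.$$
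Here $t^2=e^{-\pi|\zeta|^2}$, whose integral is $1$. So $\Sigma(e,e)=1$ and $\Sigma(e,(0,q,0))=q/(4\pi)$. By invariance, $\Sigma(e,(0,0,\alpha\otimes\alpha))=c'|\alpha|^2$ for some real $c'$. On $X$, the norm $\int|s|^2\dd\mu$ is independent of the divisor $Z$, hence of $T_{w_R}(\alpha)$. The convergence of covariances forces $c'=0$. The Cauchy--Schwarz inequality now gives $\Sigma(0,q,S)\geq q^2/(16\pi^2)$.
\end{preuve}

\subsection{Eigenvalues}

\begin{preuve}[ of Theorems~\ref{shift} and~\ref{main}]
Set $\Sigma_n(q,S)=\Sigma(0,q,S)$ and $\kappa_n=\frac nmk_\infty$. Let $u\in V_\lambda$. We have $\alpha_u=\ddc u+\frac\lambda mu\,\omega$, so $\ddc(u\alpha_u)=(\ddc u)^2+\frac\lambda m\ddc(u^2)\wedge\omega$. Using $\alpha_u^2\wedge\omega^{n-2}=-\frac1{nm}|\alpha_u|^2\omega^n$, we find
$$-m\,\ddc(u\alpha_u)\wedge\omega^{n-2}=q_u\,\omega^n.$$
In particular $\int q_u\dd\mu=0$. By~(\ref{qu}) this means that
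\begin{equation}\label{bochner}
\int|\alpha_u|^2\dd\mu=\frac nm\lambda^2\int u^2\dd\mu.
\end{equation}
Let $\rho=\rho_{\alpha_u}$ and let $v_w$ be its corrector. By~(\ref{PL}), $d\int\rho u\dd\nu=\frac1{2\pi}\int q_u\log|s|\dd\mu$. So w.o.p., for $w\in\Gamma$,
$$F_w(u):=\frac1{2\pi}\int q_u\log|s|\dd\mu-T_w(\alpha_u)=d\int\rho\,(u+v_w)\dd\nu.$$

By~(\ref{resid}), $(H-w)(u+v_w)=(\lambda-w)u$. Testing the equation of $v_w$ against $u$ gives $(w-\lambda)\int uv_w\dd\nu=F_w(u)/d$. Let $\Pi$ be the spectral projector of $H$ for the interior of $\Gamma$. Then
$$\Pi u=u+\frac1{2i\pi}\oint_\Gamma\frac{v_w}{w-\lambda}\dd w.$$
Consequently the quadratic forms $B(u)=\int u\,(H-\lambda)\Pi u\dd\nu$ and $N(u)=\int u\,\Pi u\dd\nu$ on $V_\lambda$ are given by
\begin{equation}\label{BN}
B(u)=\frac1{2i\pi d}\oint_\Gamma\frac{F_w(u)}{w-\lambda}\dd w,\qquad N(u)=\int u^2\dd\nu+\frac1{2i\pi d}\oint_\Gamma\frac{F_w(u)}{(w-\lambda)^2}\dd w.
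\end{equation}
On the exceptional event we take~(\ref{BN}) as the definition. We view $B$ and $N$ as symmetric operators.

By Lemmas~\ref{avg} and~\ref{corr}, w.o.p. $N=\mathrm{Id}+o(1)$. So $\Pi$ is injective on $V_\lambda$, and by Lemma~\ref{rough} it maps $V_\lambda$ onto the range of $\Pi$. Hence the $\lambda_j(Z)$ with $\Lambda_j=\lambda$ are exactly the eigenvalues of
$$M=\lambda+N^{-1/2}BN^{-1/2}.$$

By Proposition~\ref{local}, we may replace $T_w$ by $T_{w_R}$ in~(\ref{BN}). This changes the means of $B$ and $N$ by $o(1/d)$, and their centered parts by $o(d^{-1-n/2})$ in $L^2(\mathbb P)$. By~(\ref{PL}) we also have
$$\int u^2\dd\nu=\int u^2\dd\mu+\frac1{2\pi nd}\int\Delta_X(u^2)\log|s|\dd\mu.$$
We now apply Proposition~\ref{clt}. Since $\E\log|s|$ tends uniformly to a constant and $\int q_u\dd\mu=0$, identity~(\ref{bochner}) gives
$$\E B=-\frac{\kappa_n\lambda^2}d\,\mathrm{Id}+o(1/d),\qquad\E N=\mathrm{Id}+O(1/d).$$
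Moreover $d^{1+n/2}(N-\E N)$ is bounded in $L^2(\mathbb P)$. Applying the proposition to all combinations $\sum c_jB(u_j)$, we see that $d^{1+n/2}(B-\E B)$ converges in law to $\mathcal G_\lambda$.

Define
$$A_d=\lambda+(\E N)^{-1/2}(\E B)(\E N)^{-1/2},\qquad G_d=d^{1+n/2}(M-A_d),$$
with $G_d=0$ on the exceptional event. The map $(B,N)\mapsto N^{-1/2}BN^{-1/2}$ is smooth near $(0,\mathrm{Id})$, and its differential there is the projection onto the first factor. Therefore $G_d-d^{1+n/2}(B-\E B)\to0$ in probability. This proves Theorem~\ref{main}. Theorem~\ref{shift} follows, the case $j=0$ being trivial.
\end{preuve}

\subsection{The projective space}

\begin{preuve}[ of Corollary~\ref{proj}]
Let $\mathcal H_k$ be the complexification of the $k$-th eigenspace $V_\lambda$. In homogeneous coordinates $z$, it consists of the functions $Q(z,\bar z)/|z|^{2k}$ with $Q$ harmonic of bidegree $(k,k)$. It is irreducible under $U(n+1)$, with highest weight vector $u_k=(z_0\bar z_n/|z|^2)^k$. The construction of $B$ and $N$ is equivariant. So $A_d$ is scalar and the law of $\mathcal G_\lambda$ is invariant.

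It remains to prove simplicity. Extend $u\mapsto q_u$ to a complex quadratic map on $\mathcal H_k$. We claim that $q_u\not\equiv0$ for $u\neq0$.

First take $u=u_k$. Where $u\neq0$ we have $\ddc\log u=-4\pi k\,\omega$. So $u^{-1}\ddc u$ is the sum of $-4\pi k\,\omega$ and a form of rank one with trace $u^{-2}\nabla u\cdot\nabla u$. Since $\Delta_Xu=-4\pi k(k+n)u$, we get
$$\nabla u\cdot\nabla u=-4\pi k^2u^2,\qquad\alpha_u\cdot\alpha_u=\frac mn(4\pi k^2)^2u^2.$$
By~(\ref{qu}), $q_{u_k}=c\,u_k^2$ with $c>0$. The Cartan component $\mathcal H_{2k}$ occurs exactly once in $\Sym^2\mathcal H_k$. By Schur's lemma, $q_u$ and $c\,u^2$ have the same projection on $\mathcal H_{2k}$ for every $u=Q/|z|^{2k}\in\mathcal H_k$. This projection vanishes only if $|z|^2$ divides $Q^2$. But $|z|^2$ is irreducible in $\C[z,\bar z]$ and divides no nonzero harmonic polynomial. The claim follows.

The support of $\mathcal G_\lambda$ is a linear space $\mathcal S$ of symmetric operators. It suffices to show that the discriminant does not vanish identically on $\mathcal S$. Suppose it does, and take an element of $\mathcal S$ with the largest number of distinct eigenvalues. It has an eigenspace $V'$ of dimension at least $2$ which does not split under small perturbations in $\mathcal S$. By first order perturbation theory, every element of $\mathcal S$ compresses to a scalar on $V'$. Take $u',u''\in V'$ orthonormal and put $u=u'+iu''$. The complexified quadratic form of $\mathcal G_\lambda$ then vanishes at $u$ almost surely. Applying~(\ref{lower}) to the real and imaginary parts, we get $q_u\equiv0$, a contradiction.
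\end{preuve}

\section{Proof of the regularity estimate}\label{secreg}

We prove Theorem~\ref{reg} in three stages: local connectedness, a Poincar\'e inequality, and approximation by affine functions. Throughout, $\delta>0$ is small in terms of $n$.

\begin{lemma}\label{conn}
Let $b=d^\delta$. Uniformly in $x\in X$, w.o.p. the set $Z\cap\B_b$ lies in a single connected component of $Z\cap\B_{2b}$.
\end{lemma}

\begin{preuve}
Let $S=S_x$, and let $\mathbb D\subset\C$ be the open disc of center $0$ and radius $e^{\pi b^2}$. By~(\ref{weight}) and Lemma~\ref{gauss}, w.o.p. $S(\B_b)\subset\mathbb D$. On the other hand, on $\partial\B_{2b}\cap S^{-1}(\mathbb D)$ we have $|s|\leq2e^{-\pi b^2}$.

Suppose that $S|_{\partial\B_{2b}}$ is not a submersion at a point of the latter set. Then $\partial S$ vanishes there on the complex tangent space $T^c$ of the sphere. So the nondegenerate Gaussian vector $(s,\ep\nabla s_{|T^c})\in\C^n$ has norm at most $\theta=e^{-b^2}$ at this point. The sphere has real dimension $2n-1$. The net argument of Lemma~\ref{gauss}, with $K=d$, bounds the probability of this by $C(bd/\theta)^{2n-1}\theta^{2n}+O(d^{-k})$ for every $k$.

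Thus w.o.p. the map $S:\partial\B_{2b}\cap S^{-1}(\mathbb D)\to\mathbb D$ is a proper submersion, hence a trivial fibration. Let $\mathcal C$ be the finite set of critical values of $S$ on $\B_{2b}$. Almost surely $0\notin\mathcal C$. By Ehresmann's theorem,
$$S:\ \mathcal Y=\B_{2b}\cap S^{-1}(\mathbb D\setminus\mathcal C)\longrightarrow\mathbb D\setminus\mathcal C$$
is a locally trivial fibration by manifolds with boundary.

Since $n\geq2$, every component of a fiber meets $\partial\B_{2b}$, by the maximum principle. The monodromy preserves each component of the boundary of the fiber, so it preserves each component of the fiber. Distinct components of $Z\cap\B_{2b}$ therefore lie in distinct components of $\mathcal Y$. But $\mathcal Y$ contains $\B_b\setminus S^{-1}(\mathcal C)$, which is connected and contains $Z\cap\B_b$.
\end{preuve}

\begin{proposition}\label{poinc}
There exists $A>0$, depending only on $n$, with the following property. Let $\ell=\ep d^\delta$. W.o.p., for all $x\in X$ and all smooth real $\psi$ on $Z\cap B(x,10\ell)$,
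$$\inf_{c\in\R}\int_{B(x,\ell)}|\psi-c|^2\dd\nu\leq d^{A\delta}\ep^2\int_{B(x,10\ell)}|\nabla\psi|^2\dd\nu.$$
\end{proposition}

\begin{preuve}
We use the microscopic metric and put $b=d^\delta$. By a union bound over a net of mesh $1$, it suffices to fix $x$ and to bound $\inf_c\int_{Z\cap\B_{2b}}|\psi-c|^2$ by $b^A\mathcal D$, where $\mathcal D=\int_{Z\cap\B_{5b}}|\nabla\psi|^2$. We may assume that $\|s\|_{C^2}\leq K=b^{1/(2n)}$. Write $\mathcal A(t,r)=\{\,||\zeta|-t|\leq r\}$.

\emph{A good shell.} Call $t$ good if $|j^1s|>\theta=b^{-n-1}$ on $\mathcal A(t,10\sqrt b)$. Fix $k$, and suppose that the radii $3b+jb/k$, $1\leq j\leq k$, are all bad. Then each of these $k$ shells contains a point of a fixed net of mesh $\theta/K$ where $|j^1s|\leq C\theta$. These $k$ points are far apart, so their jets have a bounded joint density. The probability of this event is at most
$$C_k\big((bK/\theta)^{2n}\theta^{2n+2}\big)^k=C_kb^{-k}.$$
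As $k$ is arbitrary, w.o.p. there is a good $t\in[3b,4b]$.

\emph{Connectedness in the shell.} By~(\ref{ahl}), every ball of radius $\sqrt b/10$ meets $Z$. Apply Lemma~\ref{conn} with $\sqrt b$ at all points of a net of mesh $1$. Then two points of $Z$ at distance at most $\sqrt b/2$ are joined in $Z$ by a path of ambient diameter at most $5\sqrt b$. Since the sphere $|\zeta|=t$ is connected, $Z\cap\mathcal A(t,1)$ lies in one component $Z_0$ of $Z\cap\mathcal A(t,8\sqrt b)$.

\emph{The inequality in the shell.} Let $\tau=b^{-n-2}$, so that $\tau K/\theta\to0$. For $y\in Z_0$, the set $Z\cap B(y,10\tau)$ is a graph of slope $o(1)$ over a domain of $T_yZ$. Let $c_y$ be the mean of $\psi$ on $Z\cap B(y,\tau)$. The Euclidean Poincar\'e inequality gives
$$\int_{Z\cap B(y,\tau)}|\psi-c_y|^2\leq C\mathcal D,\qquad|c_y-c_{y'}|^2\leq C\tau^{-2n}\mathcal D\quad\text{if }\dist(y,y')\leq2\tau.$$
A maximal $\tau$-separated subset of $Z_0$ has $O((b/\tau)^{2n})$ points. As $Z_0$ is connected, any two of them are linked inside this subset by steps of length at most $2\tau$. So for some $c$ we have $\int_{Z\cap\mathcal A(t,1)}|\psi-c|^2\leq b^{A'}\mathcal D$, with $A'$ depending only on $n$.

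\emph{Filling the shell.} We have $\Delta_Z|\zeta|^2\geq1$. For $\varphi$ compactly supported in $Z\cap\B_{5b}$, integration by parts gives
$$\int_Z\varphi^2\leq\int_Z\varphi^2\Delta_Z|\zeta|^2\leq Cb\,\|\varphi\|_2\|\nabla\varphi\|_2.$$
Hence $\int_Z\varphi^2\leq Cb^2\int_Z|\nabla\varphi|^2$, whatever the geometry of $Z$ inside the shell. We conclude by taking $\varphi=\chi\,(\psi-c)$, where $\chi=1$ on $\B_t$, $\chi=0$ outside $\B_{t+1}$, and $|\nabla\chi|\leq C$.
\end{preuve}

We return to the metric $g_\omega$, and set $\ell=\ep d^\delta$ and $t_0=\ep d^{(A+2)\delta}$. We work on the overwhelming event where Proposition~\ref{poinc} holds, where~(\ref{ahl}) holds for radii at least $\ell/4$, and where the means in Lemma~\ref{gauss}.2 are at most $d^\delta$. In the chart centered at $x$, let $B_t=\{|z|<t\}$. For real $\psi$, define
$$e(t)=\inf_{a\text{ affine}}\Big(t^{-2n}\int_{B_t}|\psi-a|^2\dd\nu\Big)^{1/2}.$$

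\begin{lemma}\label{step}
There exist $\theta\in(0,1/8)$ and $t_1,C>0$, independent of $d$, $x$ and $\psi$, such that on this event
$$e(\theta t)\leq\theta^{2-\delta}e(t)+Ct^2\|H\psi\|_\infty\quad\text{for }t_0\leq t\leq t_1.$$
\end{lemma}

\begin{preuve}
The value of $\theta$ is fixed at the end. If no $t_1$ and $C$ work, there is a sequence of counterexamples with $t\to0$, and hence $d\to\infty$. Affine functions are harmonic, and $e(\theta t)\leq\theta^{-n}e(t)$. So we can subtract an affine function and normalize to get
$$t^{-2n}\int_{B_t}\psi^2\dd\nu=1,\qquad t^2\|H\psi\|_{L^\infty(Z\cap B_t)}\to0,\qquad e(\theta t)\geq\theta^{2-\delta}.$$

Dilate the chart by $1/t$. Let $\tilde\omega$, $\tilde\nu$ and $\Theta$ be the images of $t^{-2}\omega$, of $t^{-2n}\nu$, and of the closed positive current $t^{-2m}d^{-1}[Z]\wedge\omega^{m-1}$. Then $\tilde\omega$ tends to the flat form $\omega_0$, and the coefficients of $\Theta$ are dominated by $C\tilde\nu$. From now on, gradients and Laplacians refer to $\tilde\omega$. By~(\ref{cacc}), $\int_{B_{3/4}}|\nabla\psi|^2\dd\tilde\nu\leq C$.

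Let $\sigma=\ell/(2t)$, which tends to $0$. Let $\Phi(y)$ and $o_\psi(y)^2$ be the mean and the variance of $\psi$ on $B(y,\sigma)$ with respect to $\tilde\nu$. By~(\ref{ahl}), Proposition~\ref{poinc} and Fubini's theorem,
$$\int_{B_{1/2}}\Phi^2\dd y\leq C,\qquad\int_{B_{1/2}}o_\psi^2\dd y\leq Cd^{A\delta}(\ep/t)^2\to0.$$
Let $\phi_\sigma$ be a standard mollifier supported in $B_\sigma$. By~(\ref{PL}),
$$\phi_\sigma*\Theta=\phi_\sigma*\tilde\omega^m+O(d^\delta\ep^2/\ell^2)\to\omega_0^m$$
uniformly on $B_{1/2}$. Since $|\phi_\sigma*(\psi\Theta)-\Phi\cdot(\phi_\sigma*\Theta)|\leq Co_\psi$, it follows that
$$\phi_\sigma*(\psi\Theta)-\Phi\,\omega_0^m\to0\quad\text{in }L^2(B_{1/2}).$$

On the other hand $\ddc(\psi\Theta)=\frac1m(\Delta_Z\psi)\,\Theta\wedge\tilde\omega$, so $\ddc\big(\phi_\sigma*(\psi\Theta)\big)\to0$ uniformly. Hence the Euclidean Laplacian of $\Phi$ tends to $0$ in the Sobolev space $H^{-2}(B_{1/2})$. By the interior elliptic estimate and Rellich's theorem, a subsequence of $\Phi$ converges strongly in $L^2(B_{1/4})$ to a harmonic function $\Phi_\infty$ of norm at most $C$.

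Let $a$ be the affine Taylor polynomial of $\Phi_\infty$ at $0$. By~(\ref{ahl}) and Fubini's theorem,
$$\int_{B_\theta}|\psi-a|^2\dd\tilde\nu\leq C\int_{B_{2\theta}}\big(o_\psi^2+|\Phi-a|^2+\sigma^2\big)\dd y\longrightarrow C\int_{B_{2\theta}}|\Phi_\infty-a|^2\dd y\leq C\theta^{2n+4},$$
provided $\theta\leq1/16$. Thus $\limsup e(\theta t)\leq C_0\theta^2$, with $C_0$ independent of $\theta$ and of the sequence. This is a contradiction if $C_0\theta^\delta<1$.
\end{preuve}

The last ingredient is the mean value inequality of Michael and Simon~\cite{MS}. A divisor is minimal in $X$. So its mean curvature in a fixed isometric embedding $X\subset\R^N$ is bounded independently of the divisor. Hence there are $C,t_X>0$, depending only on $(X,g_\omega)$, such that for $y\in Z$, $t\leq t_X$, and every continuous subharmonic $\varphi\geq0$ on $Z\cap B(y,t)$,
\begin{equation}\label{mvi}
\varphi(y)\leq Ct^{-2m}\int_{Z\cap B(y,t)}\varphi\dd\vol_Z\leq C\,(d\,t^2)\,t^{-2n}\int_{B(y,t)}\varphi\dd\nu.
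\end{equation}

\begin{preuve}[ of Theorem~\ref{reg}]
We may assume that $\psi$ is real and that $\|\psi\|_*=1$. Iterating Lemma~\ref{step} gives $e(t)\leq Ct^{2-\delta}$ for $t_0\leq t\leq t_1$.

For an affine function $a$ and $t\geq t_0$, (\ref{ahl}) applied to a ball of radius $t/100$ gives
\begin{equation}\label{equiv}
\sup_{B_t}\big(|a|+t|\nabla a|\big)\leq C\Big(t^{-2n}\int_{B_t}a^2\dd\nu\Big)^{1/2}.
\end{equation}
So the minimizers for $e(t)$ and $e(2t)$ differ by $O(t^{1-\delta})$ in $C^1$. Summing over dyadic scales, the minimizer $a_x$ for $e(20t_0)$ has bounded coefficients.

For $C$ large, the functions $\big(\pm(\psi-a_x)+C|z|^2\big)_+$ are subharmonic on $Z$ in the chart. By~(\ref{mvi}),
$$|\psi-a_x|\leq\vartheta:=C\,d\,t_0^{4-\delta}\quad\text{on }Z\cap B(x,10t_0).$$
Note that $\vartheta\geq t_0^2$.

Take a maximal $t_0$-separated set $(x_j)$ in $X$, and a partition of unity $(\chi_j)$ subordinate to the balls $B(x_j,2t_0)$, with $|\nabla^k\chi_j|\leq Ct_0^{-k}$. Put $g=\sum_j\chi_ja_{x_j}$. Then $|\psi-g|\leq\vartheta$ on $Z$.

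If the supports of $\chi_j$ and $\chi_l$ meet, then $|a_{x_l}-a_{x_j}|\leq2\vartheta$ on $Z\cap B(x_j,4t_0)$. This difference has bounded $C^2$ norm, so it is within $O(t_0^2)$ of its affine Taylor polynomial at $x_j$. By~(\ref{equiv}), $|\nabla^k(a_{x_l}-a_{x_j})|\leq C\vartheta\,t_0^{-k}$ on $B(x_j,2t_0)$ for $k\leq2$. Writing $g=a_{x_j}+\sum_l\chi_l(a_{x_l}-a_{x_j})$ on the support of $\chi_j$, we get $\|g\|_{C^2}\leq C\vartheta\,t_0^{-2}$.

Both $d\,\vartheta$ and $\vartheta\,t_0^{-2}$ are $O(d^{(4A+9)\delta})$. Since $\delta$ is arbitrarily small, the theorem follows.
\end{preuve}

\end{document}
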